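# Approximating multivariate distribution functions with finite point sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider uniform approximation of an arbitrary distribution function on $[0,1]^d$ by the empirical distribution function of $N$ freely chosen points. Aistleitner, Bilyk and Nikolov asked whether any measure is harder to approximate in this sense than Lebesgue measure. We answer this by finding the order of the worst-case error in every dimension. For $d=2$ the order is $\log(N)/N$, so Lebesgue measure is hardest up to a constant. For $d\ge3$ the order is $\log(N)^{d-1/2}/N$, which exceeds the error for Lebesgue measure by a factor of order at least $\sqrt{\log N}$. This order is attained for all large $N$ by a single density with any prescribed finite number of derivatives. The lower bound is proved by a projection onto step functions with knots at design points. We also show that every measure admits an infinite sequence with error $O(\log(N)^d/N)$.

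## 1 Introduction

Let $\mathcal P^d$ be the set of Borel probability measures on $[0,1]^d$, and let $F_\mu(x)=\mu([0,x])$. For $\mu\in\mathcal P^d$ and $N\ge2$ we study the optimal star discrepancy

$$
E_N(\mu)=\inf_{z_1,\dots,z_N\in[0,1]^d}\ \sup_{x\in[0,1]^d}\Big|\frac1N\sum_{i=1}^N\mathbb 1\{z_i\preceq x\}-F_\mu(x)\Big|, \tag{1}
$$

where $\preceq$ is the coordinatewise order. For Lebesgue measure $\lambda$ it is classical that $E_N(\lambda)=O(\log(N)^{d-1}/N)$. Aistleitner, Bilyk and Nikolov (2018) proved that $E_N(\mu)=O(\log(N)^{d-1/2}/N)$ uniformly in $\mu$. They asked whether the gap is real, that is, whether some measure is more difficult to approximate than $\lambda$, and named this the *Gates of Hell Problem*. We prove that

$$
\sup_{\mu\in\mathcal P^d}E_N(\mu)\asymp
\begin{cases}\log(N)/N& \text{if } d=2,\\ \log(N)^{d-1/2}/N&\text{if } d\ge3.\end{cases} \tag{2}
$$

In terms of orders of magnitude, the answer is therefore no in the plane and yes in every higher dimension. The conclusion does not require knowing the exact order of $E_N(\lambda)$ for $d\ge3$.

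The quantity (1) controls the error of quasi-Monte Carlo integration with respect to $\mu$ for integrands of bounded Hardy–Krause variation (Aistleitner and Dick, 2015). It also determines how many synthetic records are needed to reproduce all orthant frequencies of a dataset to a given accuracy.

The obstacle to a lower bound is that the points in (1) can be placed anywhere. We handle this with a projection that resembles one in Munch, Gerds, van der Laan and Rytgaard (2024), who build on van der Laan (2017, 2023). They replace step functions with arbitrary knots by a sieve with knots at the observed points only, and show that little is lost by projecting onto it. For this they assume that the measures generated by the target are dominated by the corresponding marginals of the design. We construct a target for which every good approximation is *forced* to be nearly dominated by the design. To do so, we repeat a design in each of $K^d$ blocks. The space between the design points can then be covered by $O(K^2)$ long empty boxes. When $d\ge3$ these boxes are too few to hide a useful amount of mass in a typical block, and it remains only to study the sieve.

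Earlier upper bounds for general measures include those of Beck (1984) and Aistleitner and Dick (2014), with logarithmic exponents $2d$ and $(3d+1)/2$. Fairchild, Goering and Weiß (2021) showed that $\lambda$ is hardest when $d=1$. The exponent $d-1/2$ comes from the bound of Nikolov (2017) for Tusnády's problem, in which a given point set is to be split into two balanced parts. Matching lower bounds for that problem were recently obtained by Wei (2026) for $d=2$, and by Wengiel (2026) and Lei (2026) for $d\ge3$. Aistleitner et al. (2018) point out that such bounds do not carry over to (1), because they only concern subsets of the given points. Indeed, (2) shows that the two problems have different orders in the plane.

Section 2 introduces the sieve and an inequality between two norms on it. Section 3 describes two versions of the approximation problem and the known bounds that we use. Section 4 gives the projection argument and proves (2) for $d\ge3$. Sections 5–7 treat smooth densities, the plane, and infinite sequences. Section 8 discusses what remains open. Two longer proofs are placed in Appendices A and B.

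## 2 Step functions with knots at design points

We write $[n]=\{1,\dots,n\}$. Unless stated otherwise, constants depend only on $d$, including those implicit in $\lesssim$ and $\asymp$. A *box* is a product of half-open intervals $(a_j,b_j]\subset[0,1]$. By inclusion–exclusion, any two finite measures satisfy

$$
|\nu(B)-\mu(B)|\le2^d\|F_\nu-F_\mu\|_\infty\quad\text{for every box } B. \tag{3}
$$

**Definition 1 (Rank design).** A *rank design* is a list $X_1,\dots,X_n\in[n]^d$ such that, for each $j\in[d]$, the coordinates $X_{1,j},\dots,X_{n,j}$ are a permutation of $[n]$.

The sieve of a rank design consists of the functions

$$
f_\beta(x)=\sum_{i=1}^n\beta_i\mathbb 1\{X_i\preceq x\},\qquad x\in[n]^d,\quad\beta\in\mathbb R^n.
$$

This is the part of the highly-adaptive lasso sieve that involves all $d$ coordinates, and $\|\beta\|_1$ is the sectional variation norm (Munch et al., 2024, Section 3). We always have $\|f_\beta\|_\infty\le\|\beta\|_1$. We need a design with a strong inequality in the other direction.

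**Proposition 2.** *For $d\ge2$ there is a constant $c_d>0$ such that for every $n\ge2$ some rank design satisfies*

$$
\|f_\beta\|_\infty\ge c_d\,\frac{\log(n)^{d-1/2}}{n}\,\|\beta\|_1\quad\text{for all }\beta\in\mathbb R^n. \tag{4}
$$

*Proof.* See Appendix A. ∎

For $\beta\in\{-1,1\}^n$, inequality (4) is the lower bound of Wei (2026), Wengiel (2026) and Lei (2026). We need general coefficients because an approximating point set may repeat or reweight its points. The proof in Appendix A does not rely on these three papers.

## 3 Equally weighted and freely weighted point sets

In addition to (1) we consider approximation with arbitrary non-negative weights,

$$
W_N(\mu)=\inf\Big\{\|F_\nu-F_\mu\|_\infty:\ \nu=\sum_{i=1}^Nw_i\delta_{z_i},\ w_i\ge0,\ z_i\in[0,1]^d\Big\}.
$$

The weights need not sum to one, and $W_N(\mu)\le E_N(\mu)$.

We use three known results, each valid for all $N\ge2$. Theorem 1 of Aistleitner et al. (2018) states that

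$$
E_N(\mu)\lesssim\log(N)^{d-1/2}/N\quad\text{for all }\mu\in\mathcal P^d. \tag{5}
$$

The Halton–Hammersley construction (Halton, 1960) gives

$$
E_N(\lambda)\lesssim\log(N)^{d-1}/N. \tag{6}
$$

Finally, Schmidt (1972) proved that

$$
E_N(\lambda)\gtrsim\log(N)/N\quad\text{when }d=2. \tag{7}
$$

## 4 Lower bounds using a projection

In this section $d\ge3$. For each $n\ge2$ we fix a rank design that satisfies (4), and we repeat it periodically.

**Definition 3 (Marked cells).** Let $G$ be a box. Divide each side of $G$ into $n^2$ equal parts, which gives $n^{2d}$ *blocks*. Divide each side of each block into $n$ equal parts, which gives $n^d$ *cells* per block. Each cell has a *position* $u\in[n]^d$ within its block. The cell is *marked* if $u\in\{X_1,\dots,X_n\}$. We let $\mathcal C_n(G)$ be the set of the $n^{2d+1}$ marked cells, and $U_n(G)$ the union of the unmarked cells.

Given a measure $\nu$ and a block, the masses of the $n$ marked cells of that block are the coefficients of a function in the sieve. We regard this function as the projection of $\nu$ in that block. The first part of the next lemma bounds the total mass discarded by these projections. The lemma is proved after the main theorem.

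**Lemma 4.** *Let $\mu$ and $\nu$ be finite non-negative measures on $[0,1]^d$ with $\mu(U_n(G))=0$, and put $\delta=2^d\|F_\nu-F_\mu\|_\infty$. Then*

$$
\nu(U_n(G))\le(d-1)\,n^6\,\delta, \tag{8}
$$

*and*

$$
\delta\ge\frac{c_d}{d}\cdot\frac{\log(n)^{d-1/2}}{n^{2d+1}}\sum_{C\in\mathcal C_n(G)}|\nu(C)-\mu(C)|. \tag{9}
$$

**Theorem 5.** *If $d\ge3$, then for all $N\ge2$,*

$$
\sup_{\mu\in\mathcal P^d}E_N(\mu)\asymp\sup_{\mu\in\mathcal P^d}W_N(\mu)\asymp\frac{\log(N)^{d-1/2}}{N}.
$$

*The same holds when the suprema are restricted to measures with uniform one-dimensional marginals.*

*Proof.* By (5) it suffices to bound $W_N$ from below. Let $n$ be the smallest integer with $S:=n^{2d+1}\ge2N$. Then $n\ge2$, $S\le2^{2d+2}N$, and $\log n\ge\log(N)/(2d+1)$.

Take $G=(0,1]^d$ and let $\mu$ be uniform on the union of the marked cells. Each marked cell has mass $1/S$. The marginals of $\mu$ are uniform because the design is a rank design.

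If $\nu$ is non-negative and is supported on at most $N$ points, then at least $S/2$ marked cells have $\nu(C)=0$. The sum in (9) is thus at least $1/2$, and

$$
\|F_\nu-F_\mu\|_\infty\ge\frac{c_d}{d\,2^{d+1}}\cdot\frac{\log(n)^{d-1/2}}{S}\gtrsim\frac{\log(N)^{d-1/2}}{N}.\qquad∎
$$

*Proof of Lemma 4.* Index the cells of $G$ by $[n^3]^d$. Consider an unmarked cell with position $u$. There is exactly one $i$ with $X_{i,1}=u_1$. As $u\neq X_i$, there is a $j\in\{2,\dots,d\}$ with $X_{i,j}\ne u_j$. Hence no design point has first coordinate $u_1$ and $j$th coordinate $u_j$.

Let $T$ be the union of all cells of $G$ that have the same first index and the same $j$th index as the given cell. Then $T$ is a box, and it consists of unmarked cells. Thus $\mu(T)=0$, and $\nu(T)\le\delta$ by (3). There are at most $(d-1)(n^3)^2$ boxes of this form and they cover $U_n(G)$. Since $\nu$ is non-negative, (8) follows.

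Next fix a block $A$. Let $C_{A,i}$ be its cell with position $X_i$, and define

$$
\beta^A_i=\nu(C_{A,i})-\mu(C_{A,i}),\qquad i\in[n].
$$

For $x\in[n]^d$, the cells of $A$ with position $u\preceq x$ form a box $B$, and

$$
\nu(B)-\mu(B)=f_{\beta^A}(x)+\nu(B\cap U_n(G)).
$$

By (3) and (4),

$$
c_d\,\frac{\log(n)^{d-1/2}}{n}\,\|\beta^A\|_1\le\|f_{\beta^A}\|_\infty\le\delta+\nu(A\cap U_n(G)).
$$

Summing over the $n^{2d}$ blocks and using (8) gives

$$
c_d\,\frac{\log(n)^{d-1/2}}{n}\sum_{C\in\mathcal C_n(G)}|\nu(C)-\mu(C)|\le n^{2d}\delta+(d-1)n^6\delta\le d\,n^{2d}\delta.
$$

The last step is the only one that uses $d\ge3$. This proves (9). ∎

## 5 Smooth densities

The measure in Theorem 5 depends on $N$. We now show that one measure can be hard for all large $N$ at once, and that smoothness does not prevent this.

**Corollary 6.** *Let $d\ge3$.*

*(i) For every $r\in\mathbb N$ there are a measure $\mu\in\mathcal P^d$ with a $C^r$ density and a constant $c=c(d,r)>0$ such that*

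$$
E_N(\mu)\ge c\,\frac{\log(N)^{d-1/2}}{N}\quad\text{for all sufficiently large }N.
$$

*(ii) There is a measure $\mu\in\mathcal P^d$ with a $C^\infty$ density such that*

$$
E_N(\mu)\gtrsim\frac1N\Big(\frac{\log N}{\log\log N}\Big)^{d-1/2}\quad\text{for all sufficiently large }N.
$$

*In both cases $E_N(\mu)/E_N(\lambda)\to\infty$.*

*Proof.* For $j\ge2$ let $G_j=(1/(j+1),1/j]\times(0,1]^{d-1}$. These boxes are disjoint. Put

$$
n_j=\lceil2^{j/(6(d+r))}\rceil\ \text{ in case (i)},\qquad n_j=\lceil e^{j/\log j}\rceil\ \text{ in case (ii)}.
$$

Fix a $C^\infty$ probability density with compact support in $(0,1)^d$. In each cell of $\mathcal C_{n_j}(G_j)$ place an affinely rescaled copy of it with total mass $2^{-j}$. Let $p_j$ be the sum of these copies.

All sides of these cells have length at least $(2j^2n_j^3)^{-1}$. Hence, for every $s\in\mathbb N$,

$$
\|p_j\|_{C^s}\le C(d,s)\,2^{-j}(2j^2n_j^3)^{d+s}.
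$$

The right-hand side is summable in $j$ for $s=r$ in case (i), and for every $s$ in case (ii). We can therefore choose $j_0\ge2$ such that $\sum_{j\ge j_0}p_j$ has integral at most one. We place the remaining mass in a smooth bump supported in $\{x_1>1/2\}$. This defines a measure $\mu$ with a density of the required smoothness.

For large $N$, choose $j\ge j_0$ with $2N\le2^j<4N$. Let $\nu$ be the empirical measure of any $N$ points. Every $C\in\mathcal C_{n_j}(G_j)$ has $\mu(C)=2^{-j}$, whereas $\nu(C)$ is either zero or at least $1/N\ge2\cdot2^{-j}$. Thus

$$
|\nu(C)-\mu(C)|\ge2^{-j}>\frac1{4N}.
$$

Lemma 4 with $G=G_j$ gives $\|F_\nu-F_\mu\|_\infty\gtrsim\log(n_j)^{d-1/2}/N$. As $j\asymp\log N$, this proves (i) and (ii). The last claim follows from (6). ∎

## 6 Bivariate distributions

In the plane the empty boxes in Lemma 4 are not outnumbered by the blocks, and the conclusion of Theorem 5 is false. The construction below applies a largest-deficit rule at each node of a binary tree. Rules of this kind are familiar from apportionment and the chairman assignment problem (Tijdeman, 1980). The rule only controls each dyadic interval from one side, but that is sufficient.

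**Theorem 7.** *For all $\mu\in\mathcal P^2$ and $N\ge2$,*

$$
E_N(\mu)\le\frac{\lceil\log_2N\rceil+2}{N}.
$$

*Consequently, $\sup_{\mu\in\mathcal P^2}E_N(\mu)\asymp E_N(\lambda)\asymp\log(N)/N$.*

*Proof.* By the theorem of Sklar (1959), $F_\mu(x)=F_\rho(F_1(x_1),F_2(x_2))$, where $F_1,F_2$ are the marginal distribution functions and $\rho\in\mathcal P^2$ has uniform marginals. For $u\in(0,1]$, the quantile function satisfies $F_j^{-1}(u)\le x$ if and only if $u\le F_j(x)$. Points in $(0,1]^2$ that approximate $\rho$ are therefore mapped by $(F_1^{-1},F_2^{-1})$ to points that approximate $\mu$ at least as well. So we may assume that $\mu$ has uniform marginals.

Let $m=\lceil\log_2N\rceil$, and consider the binary tree of dyadic subintervals of $(0,1]$ of length at least $2^{-m}$. We choose points $(t/N,y_t)$ for $t=1,\dots,N$ in turn. For an interval $I$ define

$$
\begin{aligned}
e_t(I)&=\#\{s\le t:y_s\in I\}-N\mu((0,t/N]\times I),\\
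e_t^-(I)&=\#\{s<t:y_s\in I\}-N\mu((0,t/N]\times I).
\end{aligned}
$$

Both are additive in $I$. Moreover, $e_t^-(I)\le e_{t-1}(I)$, $e_t^-((0,1])=-1$, and $e_t((0,1])=0$.

To choose $y_t$, start at the root and repeatedly move to a child with the smallest value of $e_t^-$. Let $y_t$ be the right endpoint of the leaf that is reached. By additivity, $e_t^-(I)<0$ for every interval $I$ on this path, so $e_t(I)=e_t^-(I)+1<1$. For all other intervals in the tree, $e_t(I)=e_t^-(I)\le e_{t-1}(I)$. Since $e_0=0$, induction gives

$$
e_t(I)\le1\quad\text{for all $t$ and all $I$ in the tree}. \tag{10}
$$

Let $y\in[0,1]$ be a multiple of $2^{-m}$. Each of $(0,y]$ and $(y,1]$ is a disjoint union of at most $m$ intervals from the tree. By (10), both $e_t((0,y])$ and $e_t((y,1])$ are at most $m$. They sum to zero, so $|e_t((0,y])|\le m$.

For a general $x\in[0,1]^2$, round $x_1$ down to a multiple of $1/N$ and $x_2$ down to a multiple of $2^{-m}$. The number of points in $[0,x]$ does not change. As the marginals are uniform, $NF_\mu(x)$ changes by at most $1+N2^{-m}\le2$. This proves the first statement, and the second follows from (7). ∎

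Theorems 5 and 7 together establish (2). They also show that leaving the design points is necessary in the plane. Let $\mu$ be the empirical measure of the design in Proposition 2, with $d=2$ and $n=2N$, rescaled to the unit square. By (4), every measure supported on $N$ of the design points has error $\gtrsim\log(N)^{3/2}/N$. Theorem 7 achieves $O(\log(N)/N)$ for the same $\mu$.

## 7 Infinite sequences

One can also ask for a single sequence whose initial segments are all good approximations. For Lebesgue measure, the sequence of Halton (1960) has error $O(\log(N)^d/N)$. For general measures, Aistleitner et al. (2018) obtained $O(\log(N)^{d+1/2}/N)$. In contrast to Theorem 5, this gap can be closed from above.

**Proposition 8.** *For $d\ge2$ and $\mu\in\mathcal P^d$ there is a sequence $z_1,z_2,\dots$ in $[0,1]^d$ such that $\nu_N=N^{-1}\sum_{i\le N}\delta_{z_i}$ satisfies*

$$
\|F_{\nu_N}-F_\mu\|_\infty\lesssim\frac{\log(N)^d}{N}\quad\text{for all }N\ge2.
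$$

*Proof.* See Appendix B. ∎

## 8 Discussion

The projection in Lemma 4 works because the approximating measure is non-negative and the target vanishes on many boxes. Our results do not determine the worst-case order when negative weights are allowed, as they are in the highly-adaptive lasso, or when the density is bounded away from zero.

All comparisons in this paper are up to constants that depend on the dimension. In particular, Theorem 7 does not say whether Lebesgue measure has the largest leading constant in the plane. For infinite sequences and $d\ge3$, Corollary 6 and Proposition 8 place the worst-case logarithmic exponent between $d-1/2$ and $d$. We have not determined it.

## Appendix A Entropy and shattering

Let $d\ge2$. Let $\mathcal G$ be the class of functions

$$
g_\nu(x)=\nu(\{y:x\preceq y\}),\qquad x\in(0,1)^d,
$$

where $\nu$ is a finitely supported signed measure on $(0,1)^d$ with total variation at most one. This class is convex and symmetric. We first find many well separated functions in $\mathcal G$. We then deduce that $\mathcal G$ shatters a large set, which will be our design.

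The order of the entropy bound below also follows from the solution of the small ball problem for the Brownian sheet by Bilyk, Neumayer and Ullrich (2026), through the duality used by Blei, Gao and Li (2007). We give a direct proof. It combines the Haar functions of Roth (1954) with a random coding argument of the type used for sparse superposition codes (Joseph and Barron, 2012).

**Lemma 9.** *There are $c>0$ and $m_0\ge1$ such that the following holds for all integers $m\ge m_0$. With $L=m+1$ and $k=2^mL^{d-2}$, the class $\mathcal G$ contains at least $e^{ckL}$ functions with pairwise $L^2(\lambda)$-distance at least $cL^{d-3/2}/k$.*

*Proof.* **Haar coefficients.** For a dyadic interval $I$, let $h_I$ equal $1$ on the left half of $I$, $-1$ on the right half, and $0$ elsewhere. The function $\psi_I(y)=2|I|^{-1}\int_0^yh_I$ is the tent of height one on $I$. For a dyadic box $R$, let $h_R$ and $\psi_R$ be the corresponding tensor products.

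Let $\mathcal R$ be the set of dyadic boxes of volume $2^{-m}$. Such a box has side lengths $2^{-a_j}$ for a *shape* $a\in\mathbb N_0^d$ with $|a|:=\sum_ja_j=m$. The number $H$ of shapes satisfies $L^{d-1}/(d-1)!\le H\le L^{d-1}$.

The functions $h_R$, $R\in\mathcal R$, are orthogonal with squared norm $2^{-m}$. Fubini's theorem gives $\int g_\nu h_R\,d\lambda=2^{-m-d}\int\psi_R\,d\nu$. By Bessel's inequality, every finite signed measure $\nu$ satisfies

$$
\|g_\nu\|_{L^2(\lambda)}^2\ge2^{-m-2d}\sum_{R\in\mathcal R}\Big(\int\psi_R\,d\nu\Big)^2. \tag{11}
$$

**A moment bound.** Put $\kappa(x,y)=\sum_{R\in\mathcal R}\psi_R(x)\psi_R(y)\ge0$, and let $Y$ be uniform on $(0,1)^d$. We claim that, for every $x$,

$$
\mathbb E\Big[\kappa(x,Y)^2\exp\Big\{\frac{\kappa(x,Y)}{2L^{d-2}}\Big\}\Big]\le C_1L^{d-1}2^{-m}. \tag{12}
$$

Let $b_j$ be the largest integer such that $x_j$ and $Y_j$ lie in a common dyadic interval of length $2^{-b_j}$. The $b_j$ are independent, with $\mathbb P(b_j=t)=2^{-t-1}$ for $t\ge0$. The value $\kappa(x,Y)$ is at most the number of shapes $a\preceq b$. It therefore vanishes when $|b|<m$. When $|b|=m+s$ with $s\ge0$,

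$$
\kappa(x,Y)\le\min(s+1,L)^{d-1}\le(s+1)L^{d-2}.
$$

In addition,

$$
\mathbb P(|b|=m+s)\le(m+s+1)^{d-1}2^{-m-s}\le L^{d-1}(s+1)^{d-1}2^{-m-s}.
$$

Hence (12) holds with $C_1=\sum_{s\ge0}(s+1)^{3(d-1)}e^{(s+1)/2}2^{-s}$, which is finite because $e^{1/2}<2$.

**Good samples.** Let $\omega=(\sigma_i,Y_i)_{i\le k}$ consist of independent uniform signs and independent uniform points. Define

$$
\nu_\omega=\frac1k\sum_{i=1}^k\sigma_i\delta_{Y_i},\qquad
v_\omega=\Big(\sum_{i=1}^k\sigma_i\psi_R(Y_i)\Big)_{R\in\mathcal R},\qquad
\Gamma_\omega(x)=\sum_{i=1}^k\sigma_i\kappa(x,Y_i).
$$

Set $\gamma=3^{-d}/(4(d-1)!)$, $\theta=\min\{1/2,\gamma/(2C_1)\}$, and $\tau=\theta L^{2-d}$. Call $\omega$ *good* if

$$
\int\cosh(\tau\Gamma_\omega)\,d\lambda\le4e^{C_1\theta^2L}
\quad\text{and}\quad
\|v_\omega\|_2^2\ge2\gamma kL^{d-1}. \tag{13}
$$

Using $\cosh u\le1+u^2e^u$ for $u\ge0$ together with (12), we obtain

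$$
\mathbb E\cosh(\tau\Gamma_\omega(x))=\big(\mathbb E\cosh(\tau\kappa(x,Y))\big)^k\le\exp\{k\tau^2C_1L^{d-1}2^{-m}\}=e^{C_1\theta^2L}.
$$

By Markov's inequality, the first condition in (13) fails with probability at most $1/4$. For the second condition, write

$$
\|v_\omega\|_2^2=\sum_i\kappa(Y_i,Y_i)+2\sum_{i<l}\sigma_i\sigma_l\,\kappa(Y_i,Y_l).
$$

The mean is $k3^{-d}H\ge4\gamma kL^{d-1}$. The terms are uncorrelated, so by (12) the variance is at most

$$
kH^2+2k^2C_1L^{d-1}2^{-m}\lesssim kL^{2d-2}.
$$

By Chebyshev's inequality, the second condition fails with probability $O(1/k)$. For large $m$, a sample is thus good with probability at least $1/2$.

**Packing.** Fix a good $\omega$ and draw a new sample $\omega'=(\sigma_i',Y_i')_{i\le k}$. Then $\langle v_\omega,v_{\omega'}\rangle=\sum_i\sigma_i'\Gamma_\omega(Y_i')$. The exponential Markov inequality and (13) give, for large $m$,

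$$
\mathbb P\big(\langle v_\omega,v_{\omega'}\rangle\ge\gamma kL^{d-1}\big)\le\big(4e^{C_1\theta^2L-\theta\gamma L}\big)^k\le e^{-\theta\gamma kL/4}.
$$

We can therefore select good samples one at a time, keeping all pairwise inner products below $\gamma kL^{d-1}$, until we have at least $\frac12e^{\theta\gamma kL/4}$ of them. By (13), any two selected samples satisfy $\|v_\omega-v_{\omega'}\|_2^2\ge2\gamma kL^{d-1}$. Applying (11) to $\nu_\omega-\nu_{\omega'}$ and using $2^{-m}=L^{d-2}/k$, we get

$$
\|g_{\nu_\omega}-g_{\nu_{\omega'}}\|_{L^2(\lambda)}^2\ge2^{1-2d}\gamma\,L^{2d-3}/k^2.\qquad∎
$$

We next state the result that turns entropy into shattering. A finite set $A$ is *$t$-shattered* by a function class $\mathcal F$ if there is a function $h$ on $A$ with the following property. For every $A'\subset A$, some $f\in\mathcal F$ satisfies $f\ge h+t$ on $A'$ and $f\le h$ on $A\setminus A'$. Let $V(\mathcal F,t)$ be the largest size of a $t$-shattered set. Let $D(\mathcal F,t)$ be the logarithm of the largest size of a subset of $\mathcal F$ with pairwise $L^2(Q)$-distances at least $t$, maximized over finitely supported probability measures $Q$.

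**Theorem 10 (Rudelson and Vershynin, 2006, Theorem 1.3).** *Suppose that there is an $a>1$ such that $V(\mathcal F,at)\le V(\mathcal F,t)/2$ for all $t>0$. Then $D(\mathcal F,t)\le C\,V(\mathcal F,ct)$ for all $t>0$, where $c>0$ is an absolute constant and $C$ depends only on $a$.*

*Proof of Proposition 2.* We first check the hypothesis of Theorem 10 for $\mathcal G$. Let $T_1$ and $T_2$ be the coordinatewise increasing affine maps from $(0,1)^d$ onto

$$
(0,\tfrac12)\times(\tfrac12,1)\times(0,1)^{d-2}\quad\text{and}\quad(\tfrac12,1)\times(0,\tfrac12)\times(0,1)^{d-2}.
$$

No point of the first set is comparable under $\preceq$ with a point of the second. Given $g_{\nu_1},g_{\nu_2}\in\mathcal G$, let $\nu$ be the average of the image measures $T_1\nu_1$ and $T_2\nu_2$. Then $g_\nu\in\mathcal G$ and $g_\nu(T_ix)=g_{\nu_i}(x)/2$ for $i=1,2$. Hence, if $A$ is $2t$-shattered, then $T_1A\cup T_2A$ is $t$-shattered. The hypothesis thus holds for every $a\ge2$.

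The finitely many functions in Lemma 9 are constant on the interiors of the cells of a common finite grid. Their $L^2(\lambda)$-distances therefore equal their $L^2(Q)$-distances for a finitely supported $Q$. Put $M_m=kL=2^m(m+1)^{d-1}$. Lemma 9 and Theorem 10 give a constant $c'>0$ such that

$$
V(\mathcal G,t_m)\ge c'M_m,\qquad t_m=c'\,\frac{(m+1)^{d-1/2}}{M_m},\qquad m\ge m_0.
$$

Given $n\ge2$, take the smallest $m\ge m_0$ with $c'M_m\ge n$. Since $M_m\le2^dM_{m-1}$, we have $M_m\asymp n$ and $m+1\asymp\log n$. Subsets of shattered sets are shattered. Hence there is a $t$-shattered set $\{\xi_1,\dots,\xi_n\}$ with $t\gtrsim\log(n)^{d-1/2}/n$.

Let $\beta\in\mathbb R^n$. Take the two functions that the definition of shattering provides for $A'=\{\xi_i:\beta_i\ge0\}$ and for its complement. Half their difference is a function $g_\nu\in\mathcal G$ with $\beta_ig_\nu(\xi_i)\ge t|\beta_i|/2$ for all $i$. It follows that

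$$
\frac t2\|\beta\|_1\le\sum_{i=1}^n\beta_ig_\nu(\xi_i)=\int\sum_{i=1}^n\beta_i\mathbb 1\{\xi_i\preceq y\}\,d\nu(y)\le\sup_y\Big|\sum_{i=1}^n\beta_i\mathbb 1\{\xi_i\preceq y\}\Big|.
$$

Finally, let $X_i$ be the vector of coordinatewise ranks of $\xi_i$, with ties broken arbitrarily. This is a rank design. Every non-empty set $\{i:\xi_i\preceq y\}$ equals $\{i:X_i\preceq x\}$ for some $x\in[n]^d$. The last supremum is therefore at most $\|f_\beta\|_\infty$, which proves (4). ∎

## Appendix B Ordering a point set

We use the main theorem of Kulkarni, Reis and Rothvoss (2024) in the following form. There is an absolute constant $C_0$ such that, for any vectors $v_1,\dots,v_T$ in a Euclidean unit ball, there are random signs $\sigma_1,\dots,\sigma_T$ with

$$
\mathbb E\exp\Big\{C_0^{-2}\Big\langle u,\sum_{i\le t}\sigma_iv_i\Big\rangle^2\Big\}\le2\quad\text{for all $t\le T$ and all unit vectors $u$}. \tag{14}
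$$

After multiplying all signs by one independent uniform sign, we may assume that their joint distribution is symmetric.

**Lemma 11.** *Any list of $M=2^m$ points in $[0,1]^d$, $m\ge1$, can be ordered as $z_1,\dots,z_M$ so that, for all $t\le M$ and all $x$,*

$$
\Big|\sum_{i\le t}\mathbb 1\{z_i\preceq x\}-\frac tM\sum_{i\le M}\mathbb 1\{z_i\preceq x\}\Big|\lesssim m^d.
$$

*Proof.* Passing to ranks, we may assume that the points form a rank design and that $x\in[M]^d$. Let $v(z)$ be the indicator vector of the dyadic boxes of $[M]^{d-1}$ that contain $(z_2,\dots,z_d)$. Let $u(x)$ be the indicator vector of a partition of $[x_2]\times\dots\times[x_d]$ into at most $m^{d-1}$ such boxes. Both vectors have norm at most $(m+1)^{(d-1)/2}$, and

$$
\mathbb 1\{z\preceq x\}=\mathbb 1\{z_1\le x_1\}\,\langle u(x),v(z)\rangle.
$$

We split a subset $A$ of even size as follows. Sort it by the first coordinate and form consecutive pairs $(z',z'')$. Apply (14) to the vectors $v(z')-v(z'')$ divided by $2(m+1)^{(d-1)/2}$. A positive sign sends $z'$ to $A^+$ and $z''$ to $A^-$, and a negative sign does the opposite. Define

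$$
\Delta_A(x)=\#\{z\in A^+:z\preceq x\}-\#\{z\in A^-:z\preceq x\}.
$$

At most one pair is separated by the condition $z_1\le x_1$. Hence $\Delta_A(x)$ differs by at most one from the inner product of $u(x)$ with a signed partial sum of the vectors $v(z')-v(z'')$. It is also symmetric. By (14) and the standard characterizations of sub-Gaussian variables,

$$
\mathbb Ee^{s\Delta_A(x)}\le\exp\{Cs^2m^{2d-2}\}\quad\text{for all }s\in\mathbb R. \tag{15}
$$

Starting from the whole list, place $A^+$ before $A^-$ and split both halves recursively with fresh randomness. Fix $x$. Let $Q_A(t)$ be the number of points $z\preceq x$ among the first $t$ points of $A$, minus $t/|A|$ times the number of such points in $A$. Then $Q_A=0$ when $|A|=1$, and otherwise

$$
Q_A(t)=\begin{cases}Q_{A^+}(t)+(t/|A|)\,\Delta_A(x)&\text{if }t\le|A|/2,\\ Q_{A^-}(t-|A|/2)+(1-t/|A|)\,\Delta_A(x)&\text{if }t>|A|/2.\end{cases}
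$$

The quantity in the lemma is thus a sum of $m$ terms $\Delta_A(x)$, one for each level, with deterministic coefficients in $[0,1/2]$. Each term satisfies (15) conditionally on the earlier levels. The moment generating function of the sum is therefore at most $\exp\{Cs^2m^{2d-1}\}$, and its absolute value exceeds $Km^d$ with probability at most $2\exp\{-K^2m/(4C)\}$. There are $2^{m(d+1)}$ pairs $(t,x)$, so a union bound with a large constant $K$ completes the proof. ∎

*Proof of Proposition 8.* For $j\ge0$, use (5) to choose a list of $M_j=2^{2^j}$ points whose counting function differs from $M_jF_\mu$ by $O(2^{j(d-1/2)})$ in supremum norm. Order each list as in Lemma 11. For every $t\le M_j$, the counting function of the first $t$ points of list $j$ then differs from $tF_\mu$ by $O(2^{jd})$.

Concatenate the lists. If the $N$th point belongs to list $j$, then

$$
N\|F_{\nu_N}-F_\mu\|_\infty\lesssim\sum_{i\le j}2^{id}\lesssim2^{jd}.
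$$

For $j\ge1$ we have $N>M_{j-1}$, so $2^j\le2\log_2N$. The same inequality holds for $j=0$ and $N=2$. ∎
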